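# Semistable models at Iwahori level and resolutions at Γ₁(p)-level in all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Shadrach resolved the singularities of the Siegel modular variety of genus 2 with $\Gamma_1(p)$-type level. We do this in every genus, and for his unitary Shimura varieties in every signature. The main step is an equivariant semistable resolution, without base change, of the Iwahori local models of $\mathrm{GL}_n$, $\mathrm{GSp}_{2g}$ and split $\mathrm{GO}_{2g}$ in all ranks. It consists of two explicit blow-ups and has no exceptional divisor. Its dual complex is the order complex of a Bruhat order.

## 1. Introduction

Let $O$ be a discrete valuation ring with uniformizer $\pi$, fraction field $K$ and residue field $\kappa$. All schemes are of finite type over $O$, and a *flat scheme* is one that is flat over $O$.

A flat scheme $X$ with effective Cartier divisors $D_w$ is *strictly semistable* if $X_K$ is smooth, $\operatorname{div}(\pi)=\sum D_w$, and every nonempty intersection of $s\ge1$ of the $D_w$ is smooth over $\kappa$ of codimension $s$ in $X$. Near a point of the special fibre, equations $z_1,\dots,z_s$ of the divisors through that point, chosen with product $\pi$, then define a smooth map to $\operatorname{Spec}O[z]/(z_1\cdots z_s-\pi)$.

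### 1.1. Previous results

Pappas conjectured that every local model has an equivariant modification that is regular with normal crossings special fibre ([Pa], [PRS, §8.4]). At Iwahori level, the model for $\mathrm{GL}_n$ in signature $(1,n-1)$ is already semistable. Beyond this, the following was known; see also [YZZ1, Table 1].

* Semistable resolutions were constructed by de Jong for $\mathrm{GSp}_4$ (see [Sh, §5.2]), by Genestier for $\mathrm{GSp}_6$ [Ge1], and by Görtz for $\mathrm{GL}_4$ and $\mathrm{GL}_5$ ([Gö3]; see also Gora [Go]).
* Faltings constructed toroidal resolutions for $\mathrm{GL}_n$ in signature $(r,n-r)$ for small $r$ [Fa2]. A general approach through Lafforgue's compactifications was proposed in [Ge2], but those compactifications are not toroidal in general.

In arbitrary rank and signature, the known results concern larger parahoric subgroups. Faltings treated the Siegel parahoric [Fa1]. Yang, Zachos and Zhao recently treated maximal parahorics of symplectic and even orthogonal groups [YZZ1, YZZ2].

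At $\Gamma_1(p)$-level, regular models were known in signature $(1,n-1)$ [HT, HR] and in genus 2 ([Sh, Theorem 2]; see also [Ma]). Pappas and Rapoport [PR] construct integral models in much greater generality, but expect them to be rarely normal.

### 1.2. The result for Shimura varieties

Let $p$ be odd. Let $\mathcal A_0/\mathbb Z_p$ be one of the two moduli schemes with Iwahori level in [Sh]:

* the Siegel moduli scheme of chains $A_0\to\dots\to A_g$; or
* the unitary moduli scheme with group $\mathrm{GL}_n\times\mathbb G_m$ at $p$, of any signature.

Let $\mathcal A_1\to\mathcal A_0$ be Shadrach's finite flat cover. It parametrizes Oort–Tate generators of the order $p$ group schemes attached to the chain. Take for $\pi$ the Oort–Tate constant $w_p\in p\mathbb Z_p^\times$, and put $O_e=\mathbb Z_p[\pi^{1/e}]$. Shadrach's balanced Siegel model, which has pro-$p$ Iwahori level, is $\mathcal A_1\otimes O_{p-1}$.

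**Theorem 1.** *The following hold in every genus and every signature.*

*(a) There is a projective morphism $\mathcal A_0^{ss}\to\mathcal A_0$, an isomorphism on generic fibres, with $\mathcal A_0^{ss}$ strictly semistable over $\mathbb Z_p$.*

*(b) For every $e\ge1$ there is a projective morphism $\widetilde{\mathcal A}_{1,e}\to\mathcal A_1\otimes O_e$, an isomorphism on generic fibres, such that $\widetilde{\mathcal A}_{1,e}$ is regular and flat and its special fibre is a possibly nonreduced divisor with simple normal crossings.*

*(c) For some $e$, depending only on $p$ and the genus or signature, $\widetilde{\mathcal A}_{1,e}$ can be chosen strictly semistable over $O_e$.*

Shadrach's Theorem 2 is the case $g=2$, $e=1$ of (b). In §5 we read off the multiplicities in (b) from a fan in an explicit lattice. We also extend the theorem to unramified PEL data of types A and C.

### 1.3. The result for local models

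Let $\Lambda=O^n$ with basis $\mathbf e_1,\dots,\mathbf e_n$, and put
$$\Lambda_k=\langle \mathbf e_1,\dots,\mathbf e_k,\pi \mathbf e_{k+1},\dots,\pi \mathbf e_n\rangle\qquad(0\le k\le n).$$
Write $\mathrm{Gr}(\Lambda_k)$ for the Grassmannian of rank $r$ quotients. We define a closed subscheme $\mathcal F\subset\mathrm{Gr}(\Lambda)$, an integer $k_0$, and a set $\mathcal W$ of subsets of $\{1,\dots,n\}$ in three cases.

* **(A)** Here $0<r<n$, $\mathcal F=\mathrm{Gr}(\Lambda)$ and $k_0=0$. The set $\mathcal W$ consists of all $r$-element subsets.
* **(C)** Here $n=2g$ and $r=k_0=g$. The scheme $\mathcal F$ is the Lagrangian Grassmannian for the standard symplectic form with $(\mathbf e_i,\mathbf e_{n+1-i})=1$ for $i\le g$. The set $\mathcal W$ consists of the subsets containing exactly one element of each pair $\{i,n+1-i\}$.
* **(D)** Here $n=2g$ and $r=k_0=g$. The scheme $\mathcal F$ is the component containing $\langle \mathbf e_1,\dots,\mathbf e_g\rangle$ of the maximal isotropic Grassmannian of $\sum_{i\le g}x_ix_{n+1-i}$. The set $\mathcal W$ consists of the subsets as in (C) with $|w\cap[1,g]|$ even.

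Put $\rho_k(w)=|w\cap[1,k]|$. The Bruhat order on $\mathcal W$ is given by $w\le w'$ if $\rho_k(w)\le\rho_k(w')$ for all $k$.

The *local model* $M$ is the schematic closure of $\mathcal F_K$ in $\prod_{k=0}^n\mathrm{Gr}(\Lambda_k)$. In cases (A) and (C) it equals the Rapoport–Zink local model, because the latter is flat [Gö1, Gö2]. It carries universal quotients with maps $Q_0\to Q_1\to\dots\to Q_n$. Let $\mathcal G$ be a smooth $O$-group scheme acting linearly on the chain $\Lambda_\bullet$ and preserving $\mathcal F_K$, for example the Iwahori group scheme. Then $\mathcal G$ acts on $M$.

The resolution consists of two blow-ups.

1. For $k_0\le k\le n$ and $1\le j\le r$, let $I_{k,j}$ be the ideal of $j\times j$ minors of $Q_k\to Q_n$. Blow up the product of these ideals to get $M^\natural$.
2. On $M^\natural$ put $\mathfrak m_{k,j}=I_{k,j}I_{k,j-1}^{-1}$, where $I_{k,0}=(1)$. Blow up the product of all sums $\mathfrak m_{k,j}+\mathfrak m_{k',j'}$ to get $M^{ss}$.

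**Theorem 2.** *Let $O$ be any discrete valuation ring. In each of the cases (A), (C), (D):*

*(a) $M^{ss}$ is strictly semistable over $O$. The morphism $M^{ss}\to M$ is projective, $\mathcal G$-equivariant, and an isomorphism on generic fibres.*

*(b) The irreducible components $D_w$ of the special fibre are indexed by $\mathcal W$. An intersection of components is nonempty exactly when the indices form a chain, and it is then geometrically irreducible.*

*(c) For $k_0<k\le n$, the divisor of $\det(Q_{k-1}\to Q_k)$ on $M^{ss}$ is $\sum_{w\ni k}D_w$.*

*(d) $M^{ss}\to M$ is an isomorphism over an open subset whose preimage meets every $D_w$.*

*The same holds for a finite product of such local models, using the ideals of all the factors and the product order.*

This proves Pappas's conjecture for these Iwahori local models, with reduced special fibre. We do not treat ramified groups, the quadric cocharacter of orthogonal groups, or other parahoric levels.

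### 1.4. Method and credits

The key is Lemma 5. When a column is added to a matrix, the new elementary divisors interlace the old ones; over principal ideal domains this is classical (see [Th]). We show that the space of new columns, together with generators of the new elementary divisors, is *smooth* over the space of interlacing sequences. Iterating, a smooth cover of $M^\natural$ is smooth over a scheme of multiplicative Gelfand–Tsetlin patterns.

The second blow-up is the geometric form of Stanley's triangulation of an order polytope [St]. Blowing up the Grassmannian instead of the local model is an idea of Genestier [Ge1]. Lemma 6 is a variant of the theory of complete quadrics and skew forms, as used by Faltings [Fa1]. Pulling the Oort–Tate cover back to a semistable Iwahori model is Shadrach's strategy in genus 2.

## 2. Elementary divisors and sorting

### 2.1. Conventions

On a flat scheme, a function dividing a power of $\pi$ is a non-zero-divisor. So quotients by such a function are unique when they exist. An ideal containing a power of $\pi$ is invertible if and only if it is locally principal. A product of such ideals is invertible if and only if each factor is.

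Let $\mathfrak a$ be such an ideal on a flat scheme $X$. The blow-up of $\mathfrak a$ is flat and has the same generic fibre as $X$. Its points with values in a flat scheme $T$ are the maps $T\to X$ for which $\mathfrak a\mathcal O_T$ is invertible. We shall identify flat schemes by comparing their points with values in flat schemes, using Yoneda's lemma in that category.

A *fibration* will mean a smooth surjective morphism with geometrically irreducible fibres. Fibrations are stable under composition, base change and products. The preimage of a geometrically irreducible $\kappa$-scheme under a fibration is geometrically irreducible.

### 2.2. Elementary divisors

Call a map $\varphi:E\to Q$ of vector bundles *$\pi$-surjective* if $\pi$ kills its cokernel. Let $r$ be the rank of $Q$, and let $I_j(\varphi)$ be the ideal of $j\times j$ minors, for $0\le j\le r$. This is the $(r-j)$-th Fitting ideal of the cokernel. It commutes with base change and contains $\pi^j$.

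**Lemma 3.** *Let $\varphi$ be $\pi$-surjective on a flat scheme, with all $I_j(\varphi)$ invertible. Put $\mathfrak m_j=I_jI_{j-1}^{-1}$. Then $\mathcal O\supset\mathfrak m_1\supset\dots\supset\mathfrak m_r\ni\pi$, and locally $Q$ has a basis in which $\operatorname{im}\varphi=\bigoplus\mathfrak m_j$. In particular $\operatorname{im}\varphi$ is locally free of rank $r$.*

*Proof.* Locally, some entry $m_1$ of the matrix generates $I_1$. Row and column operations give $\varphi=(m_1)\oplus\varphi'$, with all entries of $\varphi'$ divisible by $m_1$. Then $I_j(\varphi)=m_1I_{j-1}(\varphi')$, and we conclude by induction on $r$. ∎

Let $X$ be a flat scheme with a finite family of $\pi$-surjective maps $\varphi_k$. Let $A$ be the set of pairs $(k,j)$ with $j$ between $1$ and the rank of the target of $\varphi_k$. The recipe of §1.3 defines a scheme $X^\natural$, ideals $\mathfrak m_a$ on it for $a\in A$, and a scheme $X^{ss}$.

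Let $\widehat X\to X^\natural$ be the $\mathbb G_m^A$-torsor of generators of the $\mathfrak m_a$. For flat $T$,
$$\widehat X(T)=\{(x,(m_a))\in X(T)\times\mathcal O(T)^A:\ I_j(x^*\varphi_k)=(m_{k,1}\cdots m_{k,j})\text{ for all }k,j\}.\tag{1}$$
All three constructions commute with flat base change on $X$. The constructions $X^\natural$ and $\widehat X$ also commute with products.

### 2.3. Sorting

Suppose a flat scheme carries invertible ideals $\mathfrak m_a\ni\pi$, for $a\in A$, whose pairwise sums are invertible. In each local ring these ideals are totally ordered. So locally we can number $A=\{a_1,\dots,a_\ell\}$ and write
$$\mathfrak m_{a_i}=(z_0\cdots z_{i-1}),\qquad \pi=z_0\cdots z_\ell .$$
For $E\subset A$, let $D_E$ be the subscheme defined by the colon ideal
$$\Big((\pi)+\sum_{a\in E}\mathfrak m_a\ :\ \bigcap_{a\notin E}\mathfrak m_a\Big).$$
Locally this ideal is $(z_i)$ if $E$ is the final segment $E_i=\{a_{i+1},\dots,a_\ell\}$. It is $(1)$ if $E$ is not a final segment. Hence the $D_E$ are Cartier divisors, compatible with pullback along maps of flat schemes, and
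$$\operatorname{div}(\pi)=\sum_E D_E,\qquad \operatorname{div}(\mathfrak m_a)=\sum_{E\ni a}D_E.\tag{2}$$

Let $R$ be a set of relations $u\mid v$, where $u$ and $v$ are among $1$, $\pi$ and symbols $m_a$. We always include the relations $m_a\mid\pi$. Families $(m_a)$ of functions on flat schemes satisfying $R$ are represented by a flat affine scheme $Z(R)$. To construct it, adjoin to $O$ the $m_a$ and the quotients $v/u$, and kill the $\pi$-torsion.

Call $E\subset A$ *allowed* if $R$ is satisfied by the family with $m_a=\pi$ for $a\in E$ and $m_a=1$ otherwise.

**Proposition 4.** *Let $X'\to X$ be smooth and surjective. Suppose that the functions $m_a$ on $\widehat{X'}$ satisfy $R$, and that $\widehat{X'}\to Z(R)$ is a fibration. Then $X^{ss}$, with the divisors $D_E$, is strictly semistable. For a nonempty set $\mathcal E$ of subsets of $A$, the intersection $D_{\mathcal E}=\bigcap_{E\in\mathcal E}D_E$ is nonempty exactly when $\mathcal E$ is a chain of allowed subsets. In that case it is geometrically irreducible.*

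*Proof.* Let $Z^{ss}$ be the blow-up of $Z(R)$ along $\prod_{a,b}(m_a,m_b)$. Blow-ups commute with flat base change, so
$$\widehat{X'}\times_{Z(R)}Z^{ss}=\widehat{X'}\times_{X^\natural}X^{ss}.$$
This scheme is a fibration over $Z^{ss}$ and is smooth and surjective over $X^{ss}$, compatibly with the $D_E$. It therefore suffices to prove the assertions for $Z^{ss}$.

For a total order $a_1<\dots<a_\ell$, let $Z_<\subset Z^{ss}$ be the open set where $m_{a_1}\mid\dots\mid m_{a_\ell}$. These sets cover $Z^{ss}$. On $Z_<$ write $m_{a_i}=z_0\cdots z_{i-1}$ for $0\le i\le\ell+1$, with the conventions $m_{a_0}=1$ and $m_{a_{\ell+1}}=\pi$.

A relation $m_{a_i}\mid m_{a_j}$ is automatic if $i\le j$. If $i>j$, it says that $z_j,\dots,z_{i-1}$ are units, and the final segments violating it are exactly $E_j,\dots,E_{i-1}$. So $Z_<$ is the open subscheme of
$$\operatorname{Spec}O[z_0,\dots,z_\ell]/(z_0\cdots z_\ell-\pi)$$
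obtained by inverting those $z_i$ for which $E_i$ is not allowed. This proves strict semistability.

It also shows that $D_{\mathcal E}$ meets $Z_<$ exactly when all members of $\mathcal E$ are allowed final segments for $<$. Such an order exists exactly when $\mathcal E$ is a chain of allowed sets.

In that case $D_{\mathcal E}\cap Z_<$ is open in an affine space over $\kappa$. Its generic point $\xi$ lies on no $D_E$ with $E\notin\mathcal E$. Suppose $D_{\mathcal E}$ also meets $Z_{<'}$. Then the members of $\mathcal E$ are final segments for $<'$. By (2), $a<'b$ implies $m_a\mid m_b$ at $\xi$, so $\xi\in Z_{<'}$. Thus $D_{\mathcal E}$ is covered by geometrically irreducible open sets that meet pairwise. ∎

## 3. Two lemmas on matrices

### 3.1. Adding a column

Let $Y$ be flat, with functions $1=m_0\mid m_1\mid\dots\mid m_r\mid\pi$. Put $d_j=m_j/m_{j-1}$ and
$$Y^+=\operatorname{Spec}_Y\mathcal O_Y[\alpha_1,\beta_1,\dots,\alpha_r,\beta_r]/(\alpha_j\beta_j-d_j)_{j}.$$
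This is flat over $Y$. Via $m'_j=m_{j-1}\alpha_j$, it represents on flat $Y$-schemes the sequences $m'$ with
$$m_{j-1}\mid m'_j\mid m_j\qquad(1\le j\le r).\tag{3}$$

Let $\varphi$ be a $\pi$-surjective matrix on $Y$ with $r$ rows and $I_j(\varphi)=(m_1\cdots m_j)$. Let $H$ be the flat $Y$-scheme of pairs $(x,m')$, where $x$ is a column vector and
$$I_j(\varphi\,|\,x)=(m'_1\cdots m'_j)\qquad(1\le j\le r).$$
It exists by (1).

**Lemma 5.** *On $H$ the relations (3) hold, and $H\to Y^+$ is a fibration.*

*Proof.* The claim is local on $Y$, and the ideals depend only on the image of $\varphi$. By Lemma 3 we may assume $\varphi=\operatorname{diag}(m_1,\dots,m_r)$.

The nonzero $j\times j$ minors of $(\varphi\,|\,x)$ are, up to sign, products of $j$ distinct $m_l$, and products of an $x_i$ with $j-1$ distinct $m_l$ where $l\ne i$. Therefore $I_j(\varphi\,|\,x)=m_1\cdots m_{j-1}J_j$, where
$$J_j=\big(\,m_j;\ \ x_i\ (i\ge j);\ \ (m_j/m_i)x_i\ (i<j)\,\big).$$
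Put $J_0=(1)$. Comparing generators gives
$$d_jJ_{j-1}\subset J_j\subset J_{j-1}.\tag{4}$$

Take a point of $H$ with values in a flat scheme. Then $f_j=m'_1\cdots m'_j/(m_1\cdots m_{j-1})$ generates $J_j$. Put $f_0=1$. By (4), and since $x_j\in J_j$, the quotients
$$\alpha_j=f_j/f_{j-1},\qquad \beta_j=d_jf_{j-1}/f_j,\qquad y_j=x_j/f_j$$
are regular functions. They satisfy $\alpha_j\beta_j=d_j$ and $m'_j=m_{j-1}\alpha_j$. This proves (3) and defines a map $H\to Y^+\times\mathbb A^r$, with coordinates $y$ on $\mathbb A^r$.

Conversely, given $(\alpha,\beta,y)$, put $f_j=\alpha_1\cdots\alpha_j$, $x_j=f_jy_j$ and $m'_j=m_{j-1}\alpha_j$. Substitution gives $J_j=f_jL_j$, where
$$L_j=\big(\,\beta_1\cdots\beta_j;\ \ \alpha_{j+1}\cdots\alpha_i\,y_i\ (i\ge j);\ \ \beta_{i+1}\cdots\beta_j\,y_i\ (i<j)\,\big).$$
So $(x,m')$ is a point of $H$ if and only if $L_j=(1)$ for all $j$.

The two constructions are mutually inverse. Hence $H$ is an open subscheme of $Y^+\times\mathbb A^r$. It contains the section $y=(1,\dots,1)$, because $y_j\in L_j$. ∎

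### 3.2. Symmetric and alternating matrices

Let $\mathsf S_g$ be the affine space of symmetric $g\times g$ matrices in case (C), and of alternating ones in case (D).

Let $Y$ be flat, with functions $d_1,\dots,d_{g+1}$ whose product divides $\pi$. Put $m_j=d_1\cdots d_j$. In case (D), assume that $d_j$ is a unit for every even $j$. Let $H_g(d)$ be the flat $Y$-scheme of matrices $S\in\mathsf S_g$ with
$$I_j(m_{g+1}1_g\,|\,S)=(m_1\cdots m_j)\qquad(1\le j\le g).$$
It exists: in the scheme (1) for $Y\times\mathsf S_g$, equate the universal generators with the given $m_j$ and kill the $\pi$-torsion.

**Lemma 6.** *$H_g(d)\to Y$ is a fibration.*

*Proof.* We use induction on $g$, the case $g=0$ being trivial. The condition for $j=1$ forces $d_1\mid S$. Dividing by $d_1$, we may assume $d_1=1$.

Fix $y\in Y$. We show that $H=H_g(d)$ is smooth over $Y$ along $H_y$, and that $H_y$ is nonempty and geometrically irreducible.

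If all $d_j$ are units at $y$, then $H=Y\times\mathsf S_g$ near $y$. Otherwise, let $\rho\ge1$ be minimal with $d_{\rho+1}(y)=0$. Shrink $Y$ so that $d_1,\dots,d_\rho$ are units. In case (D), $\rho$ is even.

At each point of $H_y$, the function $m_{g+1}$ vanishes and $S$ has rank exactly $\rho$. Then $S$ has an invertible principal $\rho\times\rho$ submatrix: take a coordinate subspace complementary to its radical. So $H_y$ is covered by the open sets $H_J\subset H$, for $|J|=\rho$, on which the principal $J$-minor is invertible.

Put the indices in $J$ first. A matrix with invertible principal $J$-minor can be written uniquely as
$$S=\begin{pmatrix}1&0\\N^t&1\end{pmatrix}\begin{pmatrix}P&0\\0&S'\end{pmatrix}\begin{pmatrix}1&N\\0&1\end{pmatrix},$$
with $P\in\mathsf S_\rho$ invertible and $S'\in\mathsf S_{g-\rho}$. The matrices $(m_{g+1}1\,|\,S)$ and $(m_{g+1}1\,|\,S')$ have isomorphic cokernels. Hence
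$$H_J\cong(\mathsf S_\rho\cap\mathrm{GL}_\rho)\times\mathbb A^{\rho(g-\rho)}\times H_{g-\rho}(m_{\rho+1},d_{\rho+2},\dots,d_{g+1}).$$
In case (D), since $\rho$ is even, the parity hypothesis is preserved and the first factor has nonempty fibres. By induction, $H_J\to Y$ is a fibration in both cases.

On $(H_J)_y$ we have $S'=0$. There the principal $J'$-minor of $S$ is $\det P$ times the square of the $J'$-minor of $(1\,|\,N)$, which is not identically zero. So the geometrically irreducible open sets $(H_J)_y$ meet pairwise, and $H_y$ is geometrically irreducible. ∎

## 4. Proof of Theorem 2

### Step 1. Reduction to the Grassmannian

Let $Q$ be the universal quotient on $\mathcal F$. Equip $\mathcal F$ with the $\pi$-surjective maps $\Lambda_k\otimes\mathcal O\to Q$, for $k_0\le k\le n$. Their ideals of minors pull back to the $I_{k,j}$ under the projection $M\to\mathcal F\subset\mathrm{Gr}(\Lambda_n)$. This gives a morphism $M^\natural\to\mathcal F^\natural$.

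We construct its inverse. On $\mathcal F^\natural$, for $k\ge k_0$, the image of $\Lambda_k\otimes\mathcal O\to Q$ is locally free of rank $r$ by Lemma 3. It defines a map to $\mathrm{Gr}(\Lambda_k)$ extending the given one on the generic fibre.

In cases (C) and (D) we also need $k<g$. The bilinear form divided by $\pi$ is a perfect pairing $\Lambda_k\times\Lambda_{n-k}\to O$. The annihilator of the subbundle already constructed in $\Lambda_{n-k}\otimes\mathcal O$ gives the required map to $\mathrm{Gr}(\Lambda_k)$.

Since $\mathcal F^\natural$ is flat, the resulting map to $\prod\mathrm{Gr}(\Lambda_k)$ factors through $M$, and hence through $M^\natural$. The two morphisms are inverse on generic fibres. They are therefore inverse, as the schemes are flat and separated. Thus $M^\natural=\mathcal F^\natural$ and $M^{ss}=\mathcal F^{ss}$.

### Step 2. A tower of fibrations

In case (A), put $X_{k_0}=\operatorname{Spec}O$ and $\varphi_{k_0}=\pi1_r$. In cases (C) and (D), put $X_{k_0}=\mathsf S_g$ and $\varphi_{k_0}=(\pi1_g\,|\,S)$. For $k>k_0$ put
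$$X_k=X_{k-1}\times\mathbb A^r,\qquad\varphi_k=(\varphi_{k-1}\,|\,v_k),$$
where $v_k$ is the coordinate vector of the new factor. Equip $X_k$ with the family $\varphi_{k_0},\dots,\varphi_k$.

Let $R_k$ consist of the relations $m_a\mid\pi$, the interlacing relations
$$m_{i-1,j-1}\mid m_{i,j}\mid m_{i-1,j}\qquad(k_0<i\le k,\ 1\le j\le r),$$
where $m_{i-1,0}=1$, and the following initial relations:

* in case (A), $\pi\mid m_{0,j}$ for all $j$;
* in case (C), $m_{g,1}\mid\dots\mid m_{g,g}$;
* in case (D), those of (C), and $m_{g,j}\mid m_{g,j-1}$ for even $j$ with $2\le j\le g+1$, where $m_{g,g+1}=\pi$.

Put $Z_k=Z(R_k)$. We claim that $\widehat X_k\to Z_k$ is a fibration.

For $k=k_0$ it is an isomorphism in case (A). In the other cases the claim is Lemma 6 with $Y=Z_g$.

For the inductive step, apply §3.1 to the row $(m_{k-1,j})_j$. Comparing flat points gives $Z_k=Z_{k-1}^+$, and identifies $\widehat X_k$ with the scheme $H$ for $Y=\widehat X_{k-1}$. The map in question is the composite
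$$\widehat X_k\longrightarrow\widehat X_{k-1}^{\,+}=\widehat X_{k-1}\times_{Z_{k-1}}Z_k\longrightarrow Z_k .$$
The first arrow is a fibration by Lemma 5, and the second is one by induction. This proves the claim.

Let $R$ be $R_n$ together with the relations $m_{n,j}\mid1$. Then $Z=Z(R)$ is open in $Z_n$.

### Step 3. A smooth cover of $\mathcal F$

We construct a smooth surjection $X'\to\mathcal F$ such that $\widehat{X'}\to Z$ is a fibration.

*Case (A).* Let $X'\subset X_n$ be the open set where $(v_1|\dots|v_n)$ has rank $r$. It is a $\mathrm{GL}_r$-torsor over $\mathcal F$. On it, the image of $\Lambda_k\otimes\mathcal O$ in $Q=\mathcal O^r$ is $\operatorname{im}\varphi_k$. So $\widehat{X'}$ is open in $\widehat X_n$ and maps to $Z$.

It remains to see that $\widehat{X'}$ meets every fibre of $\widehat X_n$ over $Z$. Over a point of $Z_\kappa$, the map $\varphi_n$ is surjective and $\pi=0$, so the whole fibre lies in $\widehat{X'}$. Over a point of $Z_K$, the fibre is the space of all matrices, which contains matrices of rank $r$.

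*Cases (C) and (D).* Put $V=\langle\mathbf e_1,\dots,\mathbf e_g\rangle$ and $V^-=\langle\mathbf e_{g+1},\dots,\mathbf e_n\rangle$. Let $\Theta$ be the antidiagonal unit matrix of size $g$. Sending $S$ to the quotient map $(S\,|\,\Theta)$ identifies $\mathsf S_g$ with the open set $\mathcal F^\circ\subset\mathcal F$ of subspaces transverse to $V^-$.

Write $B=(v_{g+1}|\dots|v_n)$, and let $X^\circ\subset X_n$ be the open set where $B$ is invertible. Put $\gamma=\Theta B^{-1}$. The map
$$X^\circ\to\mathcal F^\circ,\qquad(S,B)\mapsto(\gamma S\gamma^t\,|\,\Theta)$$
is smooth and surjective. Under it, for $k\ge g$, the image of $\Lambda_k\otimes\mathcal O$ in $\mathcal O^g$ is $\gamma(\operatorname{im}\varphi_k)$. So the ideals of minors agree.

We check that the open set $\widehat{X^\circ}\subset\widehat X_n$ meets every fibre over $Z$. Over $Z_K$ this is clear as before. At a geometric point over $Z_\kappa$, the matrix $(S\,|\,B)$ has rank $g$, so $B+SC$ is invertible for some matrix $C$. The additive group of $g\times g$ matrices acts on $X_n$ by $B\mapsto B+SC$. It preserves every $\operatorname{im}\varphi_k$, so it acts on $\widehat X_n$ over $Z_n$. Hence $\widehat{X^\circ}$ meets the fibre, and $\widehat{X^\circ}\to Z$ is a fibration.

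Let $U\cong\mathsf S_g$ be the unipotent radical of the stabilizer of $V$ in $\mathrm{Sp}_{2g}$, respectively $\mathrm{SO}_{2g}$. It acts trivially on $V$ and on $\Lambda/V$. So it preserves $\Lambda_k$ for $k\ge g$, and hence our ideals on $\mathcal F$.

The action map $U\times\mathcal F^\circ\to\mathcal F$ is smooth. To see that it is surjective, let $F$ be a geometric point of $\mathcal F$. Consider the irreducible family of maximal isotropic subspaces containing $V^-$. The subspaces $uV^-$, for $u\in U$, form a nonempty open subset of it. So do the subspaces transverse to $F$: if $F=hV$ with $h$ in the connected group, then $hV^-$ is one of them. These two open subsets meet, which gives $F\in u\mathcal F^\circ$ for some $u$.

Thus $X'=U\times X^\circ$ is a smooth cover of $\mathcal F$, and $\widehat{X'}=U\times\widehat{X^\circ}\to Z$ is a fibration.

### Step 4. The special fibre

By Proposition 4, $M^{ss}=\mathcal F^{ss}$ is strictly semistable. We now list the allowed sets.

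In a solution of $R$ with values in $\{1,\pi\}$, row $k$ consists of some number $\rho_k$ of ones followed by copies of $\pi$. Interlacing says that $\rho_k-\rho_{k-1}\in\{0,1\}$. The final relations say that $\rho_n=r$. The initial relations say that $\rho_0=0$ in case (A) and that $\rho_g$ is even in case (D). They impose nothing further in case (C).

These sequences are exactly the sequences $(\rho_k(w))_{k\ge k_0}$ for $w\in\mathcal W$. The corresponding allowed set is
$$E(w)=\{(k,j):j>\rho_k(w)\}.$$
We have $E(w)\supset E(w')$ if and only if $w\le w'$. In cases (C) and (D) this uses the identity $\rho_{n-k}(w)=\rho_k(w)+g-k$. Putting $D_w=D_{E(w)}$, Proposition 4 gives (b).

By (2), the ideal $I_{k,r}=\prod_j\mathfrak m_{k,j}$ has divisor $\sum_w(r-\rho_k(w))D_w$. It is generated by $\det(Q_k\to Q_n)$. Subtracting the formula for $k$ from the formula for $k-1$ gives (c).

### Step 5. The remaining assertions

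The maps $Q_k\to Q_n$ are $\mathcal G$-equivariant, so the centres of both blow-ups are $\mathcal G$-stable. Since $\mathcal G$ is flat, its action lifts. This completes (a).

For (d), let $U_w\subset M$ be the open set where, for every $k$, the basis vectors of $\Lambda_k$ indexed by $w$ map to a basis of $Q_k$. It contains the $O$-point defined by the subspace $\langle\mathbf e_i:i\notin w\rangle$. On $U_w$ the map $Q_k\to Q_n$ is diagonal, with $\rho_k(w)$ entries equal to $1$ and the others equal to $\pi$. So both blow-ups are isomorphisms over $U_w$, and the special fibre of $U_w$ is a nonempty open subset of $D_w$.

For a product of local models, take the product of the fibrations of Step 3 and apply Proposition 4. The allowed sets are the tuples of allowed sets, and the rest of the proof is unchanged. ∎

## 5. Shimura varieties

### 5.1. Iwahori level

Suppose that a scheme $\mathcal S$ has a *local model diagram* $\mathcal S\leftarrow\widetilde{\mathcal S}\to M$. This means that the left map is a $\mathcal G$-torsor and the right map is smooth and equivariant. Here $M$ is a product as in Theorem 2.

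The maps $Q_k\to Q_n$ descend to $\mathcal S$, so $\mathcal S^{ss}$ is defined. The scheme $\widetilde{\mathcal S}^{ss}$ is smooth over $M^{ss}$, and smooth and surjective over $\mathcal S^{ss}$. This gives:

**Corollary 7.** *$\mathcal S^{ss}$ is strictly semistable, with divisors $D_w$ for $w\in\mathcal W$, possibly disconnected or empty. They can meet only if their indices form a chain, and Theorem 2(c) holds on $\mathcal S^{ss}$.*

The schemes $\mathcal A_0$ have such diagrams over $\mathbb Z_p$ ([RZ, Chapter 3]; see [Sh, §§2, 4]). This proves Theorem 1(a).

In the unitary case $Q_k=e_{11}\operatorname{Lie}A_k$, in the notation of [Sh]. In the Siegel case, the similitude $\mathbf e_i\mapsto\mathbf e_{g+i}$, $\mathbf e_{g+i}\mapsto-\pi^{-1}\mathbf e_i$ (for $i\le g$) shifts the periodic lattice chain by $g$. We may therefore index so that $Q_{g+i}=\operatorname{Lie}A_i$. The first blow-up is then along the ideals of minors of the maps $\operatorname{Lie}A_i\to\operatorname{Lie}A_g$.

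### 5.2. Kummer covers

Assume now that $K$ has characteristic $0$. Let $q$ be a positive integer invertible in $O$, and suppose that $O$ contains the $q$-th roots of unity.

Let $(\mathcal X,(D_w)_{w\in\mathcal W})$ be strictly semistable, where $\mathcal W$ may be any nonempty finite index set. Let $Y\to\mathcal X_K$ be a $\mu_q^I$-torsor which, locally on $\mathcal X$, is given by equations
$$u_i^q=\varepsilon_i\prod_wz_w^{c_{iw}}\qquad(i\in I).\tag{5}$$
Here $z_w$ is an equation of $D_w$, the $\varepsilon_i$ are units on the open set of $\mathcal X$ in question, and the $c_{iw}$ are fixed integers.

For $e\ge1$ let $O_e=O[\varpi]/(\varpi^e-\pi)$, with fraction field $K_e$. For $a\in\mathbb Z^{\mathcal W}$ put $c_i(a)=\sum_w c_{iw}a_w$ and $h(a)=\sum_w a_w$. Define the lattice
$$N_e=\{a\in\mathbb Z^{\mathcal W}:\ q\mid c_i(a)\text{ for all }i,\ \ e\mid h(a)\}.$$

A subdivision is *projective* if its maximal cells are the domains of linearity of a rational concave piecewise linear function. We use two results from [KKMS, Chapters I and III].

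* Every strictly convex rational polyhedral cone has a projective subdivision into unimodular cones.
* (Knudsen–Mumford–Waterman.) For every lattice polytope $P$, some dilate $cP$ with $c\ge1$ an integer has a projective unimodular triangulation.

**Proposition 8.** *Let $\Sigma$ be a projective subdivision of $\mathbb R_{\ge0}^{\mathcal W}$ that is unimodular for $N_e$. There is a regular flat $O_e$-scheme $\widetilde Y$, projective over $\mathcal X$, with generic fibre $Y\otimes K_e$ and*
$$\operatorname{div}(\varpi)=\sum_\nu\frac{h(\nu)}{e}\,C_\nu .$$
*Here $\nu$ runs over the primitive generators in $N_e$ of the rays of $\Sigma$. An intersection of $s$ distinct divisors $C_{\nu_1},\dots,C_{\nu_s}$ is smooth over $\kappa$ of codimension $s$, or empty. It is nonempty exactly when the $\nu_l$ span a cone of $\Sigma$ and the $D_w$ with $w\in\bigcup_l\operatorname{supp}\nu_l$ have a common point.*

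*For some $e$ and $\Sigma$, depending only on $q$ and $(c_{iw})$, the scheme $\widetilde Y$ is strictly semistable over $O_e$.*

*Proof.* **Construction.** Take a concave function defining $\Sigma$. After scaling it and adding a linear function, it has the form $\min_\tau\langle b_\tau,\cdot\rangle$ with $b_\tau\in\mathbb Z_{\ge0}^{\mathcal W}$, where $\tau$ runs over the maximal cones. Let $\mathfrak a\subset O[z_w]$ be the ideal generated by the monomials $z^{b_\tau}$.

Let $V_\Sigma$ be the smooth toric $O$-scheme of $(N_e,\Sigma)$. The normalization of $\operatorname{Bl}_{\mathfrak a}\mathbb A^{\mathcal W}$ is the toric scheme of $(\mathbb Z^{\mathcal W},\Sigma)$, and $N_e$ has finite index in $\mathbb Z^{\mathcal W}$. So $V_\Sigma\to\operatorname{Bl}_{\mathfrak a}\mathbb A^{\mathcal W}$ is finite.

Substituting local equations of the $D_w$ into $\mathfrak a$ gives a well-defined ideal on $\mathcal X$, which is trivial on $\mathcal X_K$. Define $\widetilde Y$ to be the normalization of $\operatorname{Bl}_{\mathfrak a}\mathcal X$ in $Y\otimes K_e$. Both blowing up and normalization commute with smooth base change on $\mathcal X$.

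**A smooth chart.** Put $\mathcal B=\operatorname{Spec}O[z_w]/(\prod z_w-\pi)$ and $T=\{t\in\mathbb G_m^{\mathcal W}:\prod t_w=1\}$. Locally on $\mathcal X$, choose the equations $z_w$ with product $\pi$. The map
$$\mathcal X\times T\to\mathcal B,\qquad(x,t)\mapsto(t_wz_w(x))$$
is smooth. This is clear on the generic fibre. Near a point of the special fibre, take $z_w=1$ for the divisors not through the point and use the chart from §1.

Next extract $q$-th roots of units, which is étale. We obtain a smooth surjection $\mathcal X'\to\mathcal X$ and a smooth map $\mathcal X'\to\mathcal B$. Over $\mathcal X'_K$, the cover $Y\otimes K_e$ is the pullback of the cover
$$\Gamma=\Big\{(z,u,\varpi):\ u_i^q=\prod z_w^{c_{iw}},\ \ \varpi^e=\prod z_w\Big\}\longrightarrow\mathbb G_{m,K}^{\mathcal W}.$$

Now $\Gamma$ is a diagonalizable group. Its identity component $\Gamma^0$ is the torus with cocharacter lattice $N_e$. The quotient $\Gamma/\mu_q^I=\{\varpi^e=\prod z_w\}$ is connected. So $\Gamma$ is a disjoint union of translates of $\Gamma^0$ by elements of $\mu_q^I(K)$, and these translations fix $z$ and $\varpi$. Over $\mathcal X'$, therefore, $Y\otimes K_e$ is a disjoint union of copies of the generic fibre of
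$$Y'=\mathcal X'\times_{\mathbb A^{\mathcal W}}V_\Sigma .$$

The scheme $Y'$ is smooth over $\mathcal B\times_{\mathbb A^{\mathcal W}}V_\Sigma$. On the chart of a maximal cone with generators $\nu_l$ we have $z_w=\prod_lx_l^{(\nu_l)_w}$, and this last scheme is
$$\operatorname{Spec}O[x]\Big/\Big(\prod_lx_l^{h(\nu_l)}-\pi\Big)=\operatorname{Spec}O_e[x]\Big/\Big(\prod_lx_l^{h(\nu_l)/e}-\varpi\Big).\tag{6}$$
So $Y'$ is regular and flat. It is finite over $\mathcal X'\times_{\mathbb A^{\mathcal W}}\operatorname{Bl}_{\mathfrak a}\mathbb A^{\mathcal W}$. Being flat, it factors through the closure of the generic fibre, which is $\operatorname{Bl}_{\mathfrak a}\mathcal X'$.

Hence $\widetilde Y\times_{\mathcal X}\mathcal X'$ is a disjoint union of copies of $Y'$. By descent, $\widetilde Y$ is regular, flat, and finite over $\operatorname{Bl}_{\mathfrak a}\mathcal X$.

**The special fibre.** To an irreducible component $C$ of the special fibre attach the vector $(\operatorname{ord}_Cz_w)_w$. Let $C_\nu$ be the sum of the components with vector $\nu$. In the chart (6), $C_{\nu_l}$ corresponds to $x_l=0$, and the other $C_\nu$ are absent. This gives the multiplicities and the smoothness and codimension of the intersections. It also shows that the stated conditions for nonemptiness are necessary.

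Conversely, let $J=\bigcup_l\operatorname{supp}\nu_l$. A generic point of $\bigcap_{w\in J}D_w$ in $\mathcal X'$ maps to the torus orbit of $\mathbb A^{\mathcal W}_\kappa$ indexed by $J$. The orbit of the cone spanned by the $\nu_l$ surjects onto that orbit. So the intersection is nonempty.

**Semistability.** The simplex $P=\mathbb R_{\ge0}^{\mathcal W}\cap\{h=q\}$ has its vertices in the affine lattice $N_1\cap\{h=q\}$. Choose $c$ such that $cP$ has a projective triangulation that is unimodular for $N_1\cap\{h=cq\}$. Put $e=cq$, and let $\Sigma$ be the fan over this triangulation. It is projective and unimodular for $N_e$, and every ray has $h(\nu)=e$. So all the multiplicities equal $1$. ∎

### 5.3. Proof of Theorem 1(b) and (c)

For $k_0<k\le n$, let $G_k$ be the group scheme of order $p$ on $\mathcal A_0$ attached to the step $Q_{k-1}\to Q_k$. By [OT], locally $G_k=\operatorname{Spec}\mathcal O[u]/(u^p-\delta_ku)$. By definition, $\mathcal A_1$ is locally given by the equations $u_k^{p-1}=\delta_k$.

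The module $\omega_{G_k}$ of invariant differentials is locally $\mathcal O/(\delta_k)$. It is also the cokernel of $Q_k^\vee\to Q_{k-1}^\vee$. Comparing Fitting ideals gives
$$(\delta_k)=\big(\det(Q_{k-1}\to Q_k)\big),$$
as in [Sh, §3.3]. By Corollary 7, the divisor of $\delta_k$ on $\mathcal A_0^{ss}$ is $\sum_{w\ni k}D_w$.

So Proposition 8 applies to $\mathcal X=\mathcal A_0^{ss}$ and $Y=\mathcal A_1\otimes\mathbb Q_p$, with $q=p-1$ and
$$N_e=\Big\{a\in\mathbb Z^{\mathcal W}:\ \sum_{w\ni k}a_w\equiv0 \bmod (p-1)\ \ (k_0<k\le n),\quad \sum_wa_w\equiv0\bmod e\Big\}.$$
Put $\widetilde{\mathcal A}_{1,e}=\widetilde Y$. This scheme is normal, and $\mathcal A_1\otimes O_e$ is finite over $\mathcal A_0$. So the identification of generic fibres extends to a morphism $\widetilde{\mathcal A}_{1,e}\to\mathcal A_1\otimes O_e$. It is projective because $\widetilde{\mathcal A}_{1,e}$ is projective over $\mathcal A_0$. This proves (b). The last assertion of Proposition 8 gives (c). ∎

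**Example.** Let $g=2$, $e=1$ and $q=p-1$. Label $w$ by whether it contains $3$ and $4$, and write $a=(a_{00},a_{01},a_{10},a_{11})$. The lattice $N_1$ is given by $a_{01}+a_{11}\equiv a_{10}+a_{11}\equiv0 \pmod q$, and has index $q^2$.

Star subdivide the orthant successively at $(0,q-b,q-b,b)$ for $b=0,\dots,q-1$. Every maximal cone of the result has determinant $q^2$, so the fan is unimodular. The multiplicities are $1,\ p-1,\ p-1$ and $2p-2,\ 2p-3,\dots,p-1$. These are the $p+3$ multiplicities that Shadrach found on his resolved local model [Sh, §5.5].

### 5.4. Other Shimura varieties

**Corollary 9.** *Let $O$ be the ring of integers of a $p$-adic field, and let $\mathcal S$ be as in §5.1. Let $Y\to\mathcal S_K$ be a torsor under a finite abelian group of order prime to $p$. After a finite unramified extension of $O$, the scheme $Y$ has a regular flat model, projective over $\mathcal S$, whose special fibre is a possibly nonreduced divisor with simple normal crossings. After a further finite extension it has a strictly semistable model, projective over $\mathcal S$.*

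*Proof.* After an unramified extension, the group embeds in some $\mu_q^I$ with $p\nmid q$ and $\mu_q\subset O$. The induced $\mu_q^I$-torsor is a disjoint union of copies of $Y$, so it suffices to treat that torsor.

Take $\mathcal X=\mathcal S^{ss}$, and take for the $D_w$ the irreducible components of its special fibre. The local rings of $\mathcal X$ are factorial, so Kummer theory gives local equations of the form (5). The exponent $c_{iw}$ modulo $q$ is the valuation along $D_w$ of the $i$-th Kummer class. It is therefore independent of the chart, and Proposition 8 applies. ∎

For unramified PEL data of type A or C with Iwahori level at an odd prime $p$, the diagram of §5.1 exists after an unramified base change [RZ, Gö1, Gö2]. Corollary 9 therefore applies to these Shimura varieties at every level between the pro-$p$ Iwahori subgroup and the Iwahori subgroup. By normality, the resulting models map to every model of $Y$ that is finite over $\mathcal S$, including those of [PR].

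## References

* [Fa1] G. Faltings, *Explicit resolution of local singularities of moduli-spaces*, J. reine angew. Math. 483 (1997).
* [Fa2] G. Faltings, *Toroidal resolutions for some matrix singularities*, in Moduli of Abelian Varieties, Progr. Math. 195 (2001).
* [Ge1] A. Genestier, *Un modèle semi-stable de la variété de Siegel de genre 3 avec structures de niveau de type Γ₀(p)*, Compositio Math. 123 (2000).
* [Ge2] A. Genestier, *A toroidal resolution for the bad reduction of some Shimura varieties*, arXiv:math/9912054.
* [Go] F. Gora, *Local models, Mustafin varieties and semi-stable resolutions*, arXiv:1912.12492.
* [Gö1] U. Görtz, *On the flatness of models of certain Shimura varieties of PEL-type*, Math. Ann. 321 (2001).
* [Gö2] U. Görtz, *On the flatness of local models for the symplectic group*, Adv. Math. 176 (2003).
* [Gö3] U. Görtz, *Computing the alternating trace of Frobenius on the sheaves of nearby cycles on local models for GL₄ and GL₅*, J. Algebra 278 (2004).
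* [HR] T. Haines, M. Rapoport, *Shimura varieties with Γ₁(p)-level via Hecke algebra isomorphisms: the Drinfeld case*, Ann. Sci. École Norm. Sup. 45 (2012).
* [HT] M. Harris, R. Taylor, *Regular models of certain Shimura varieties*, Asian J. Math. 6 (2002).
* [KKMS] G. Kempf, F. Knudsen, D. Mumford, B. Saint-Donat, *Toroidal Embeddings I*, Lecture Notes in Math. 339 (1973).
* [Ma] G. Marazza, *Trace of Frobenius on nearby cycles for a Γ₁(p)-local model*, arXiv:2509.21204.
* [OT] F. Oort, J. Tate, *Group schemes of prime order*, Ann. Sci. École Norm. Sup. 3 (1970).
* [Pa] G. Pappas, *On the arithmetic moduli schemes of PEL Shimura varieties*, J. Algebraic Geom. 9 (2000).
* [PR] G. Pappas, M. Rapoport, *Toric schemes and integral models for Shimura varieties with Γ₁(p)-type level*, arXiv:2602.23245.
* [PRS] G. Pappas, M. Rapoport, B. Smithling, *Local models of Shimura varieties, I. Geometry and combinatorics*, in Handbook of Moduli III (2013).
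* [RZ] M. Rapoport, Th. Zink, *Period Spaces for p-divisible Groups*, Ann. of Math. Studies 141 (1996).
* [Sh] R. Shadrach, *Integral models of certain PEL Shimura varieties with Γ₁(p)-type level structure*, arXiv:1309.3485.
* [St] R. Stanley, *Two poset polytopes*, Discrete Comput. Geom. 1 (1986).
* [Th] R. C. Thompson, *Interlacing inequalities for invariant factors*, Linear Algebra Appl. 24 (1979).
* [YZZ1] J. Yang, I. Zachos, Z. Zhao, *On semi-stable integral models for Shimura varieties*, arXiv:2608.07105.
* [YZZ2] J. Yang, I. Zachos, Z. Zhao, *Regular integral models of Shimura varieties and a conjecture of Pappas*, arXiv:2610.09475.
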